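\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{enumitem}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\ho}{\left(\frac{d}{dt}-\Delta\right)}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\n}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\ra}{\rightarrow}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title{A note on noncollapsing without mean convexity}
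\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on any compact embedded mean curvature flow in $\bb{R}^{n+1}$, solutions of the heat equation satisfy a $C^{1/2}$ estimate with respect to the distance of the surrounding space. The constant depends only on $n$, so the estimate holds up to the first singular time with no assumption on curvature, area or topology. It follows from a new monotonicity formula, which is a parabolic form of the Choi--Wang inequality. As an application we obtain Ilmanen's multiplicity one conjecture, in every dimension, at points where the curvature of the rescaled flow concentrates on a set which is removable for the heat equation. The general conjecture is not settled here.
\end{abstract}
\maketitle

\section{Introduction}

Much of what is known about singularities of Mean Curvature Flow (MCF) rests on estimates which keep distinct sheets of an embedded solution apart. For plane curves these are Hamilton's isoperimetric estimate \cite{Hamilton} and Huisken's distance comparison \cite{HuiskenDistance}. For mean convex hypersurfaces there is the noncollapsing theory of White \cite{White} and Sheng--Wang \cite{ShengWang}, which Andrews \cite{Andrews} derived from a maximum principle for a function of two points. Without a sign on the mean curvature, the central question is Ilmanen's conjecture \cite{Ilmanen} that tangent flows of an embedded solution have multiplicity one. For surfaces in $\bb{R}^3$ this was proved by Li and Wang \cite{LiWang} when the mean curvature is of type I, and in general by Bamler and Kleiner \cite{BamlerKleiner}. Both proofs depend on the Gauss--Bonnet theorem. In dimensions $n\geq 3$ the conjecture is open. We know of no earlier two-point estimate which applies to every embedded flow and compares sheets of the same connected hypersurface up to the singular time. For the distance between two disjoint flows, see the recent work of Colding and Minicozzi \cite{ColdingMinicozzi}.

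In this note we give such an estimate. In place of the intrinsic distance between two points, we measure how well solutions of the heat equation on the flow can tell them apart. Our first result is:
\begin{center}
\emph{Extend a solution of the heat equation harmonically to both sides of an embedded flow. Then the Dirichlet energy of the extension is monotone.}
\end{center}
The precise statement is Proposition \ref{prop:monotone}. On a stationary flow it reduces to the eigenvalue bound of Choi and Wang \cite{ChoiWang}, and we borrow from them the device of applying Reilly's formula \cite{Reilly} to a harmonic extension. The new observation is that, for a moving hypersurface, the mean curvature term in Reilly's formula is exactly the term produced by the motion of the boundary. From this we deduce:
\begin{center}
\emph{On every compact embedded MCF, solutions of the heat equation with Lipschitz initial data are $C^{1/2}$ in the ambient distance, with a constant depending only on the dimension.}
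\end{center}
This is Theorem \ref{thm:holder}, our main result. It says that two sheets can only come together if heat passes between them at a definite rate. Heat does not pass through very small sets, and so we obtain:
\begin{center}
\emph{In every dimension, tangent flows have multiplicity one provided that the rescaled flows converge smoothly away from a removable set.}
\end{center}
See Theorem \ref{thm:multone}, and Corollary \ref{cor:submanifold} for a criterion in terms of pointwise curvature bounds. No integral bound on the curvature and no bound on the Morse index is assumed. The idea of excluding multiplicity by a spectral gap goes back to Choi and Schoen \cite{ChoiSchoen}, who used it for minimal surfaces.

We stress that Theorem \ref{thm:holder} is unconditional while Theorem \ref{thm:multone} is not. We do not prove that the set of curvature concentration is always removable. In particular we do not prove Ilmanen's conjecture in full, and we do not recover the theorem of Bamler and Kleiner.

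\section{Notation}

Let $M^n$ be a closed manifold, not necessarily connected. We consider smooth embeddings $X:M^n\times[0,T)\ra\bb{R}^{n+1}$ with
\[\frac{dX}{dt}=-H\nu\ ,\]
and we write $M_t=X(M^n,t)$. Our signs are such that a sphere with its outward normal has positive second fundamental form $A$ and positive mean curvature $H$. We use $D$ for ambient derivatives, and $\n$, $\Delta$ for derivatives on the hypersurface. A smooth function $f$ on the flow is \emph{caloric} if $\ho f=0$. Lipschitz constants always refer to the distance of $\bb{R}^{n+1}$. Since $M_t$ is compact and embedded, every smooth function on it has a finite Lipschitz constant.

If $\phi$ is a smooth function on $\bb{R}^{n+1}\times\bb{R}$, then its restriction to the flow satisfies
\begin{equation}\label{eq:ambient}
\ho\phi=\partial_t\phi-\operatorname{tr}_{TM_t}D^2\phi\ .
\end{equation}

For $x_0\in\bb{R}^{n+1}$ and $t_0>0$, the \emph{rescaled flow about $(x_0,t_0)$} is
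\[\Sigma_\tau=\frac{M_t-x_0}{\sqrt{t_0-t}}\ ,\qquad \tau=-\log(t_0-t)\ ,\]
defined for $0\leq t<\min\{t_0,T\}$. We write $z$ for the rescaled position and $w=\frac14|z|^2$. Then $\Sigma_\tau$ has normal velocity $-H_w\nu$, and a caloric function becomes a solution of
\begin{equation}\label{eq:drift}
\partial_\tau f=\cL f\ .
\end{equation}
Here $\partial_\tau$ is the derivative along normal trajectories, and
\begin{equation}\label{eq:weighted}
H_w=H-D_\nu w\ ,\qquad \cL f=\Delta f-\ip{\n w}{\n f}\ .
\end{equation}

\section{Monotonicity of the extension energy}

It costs nothing to work in a general weighted manifold. Let $(N,g)$ be a compact connected Riemannian manifold whose boundary is convex or empty, let $w\in C^\infty(N)$, and put $\Ric_w=\Ric+D^2w$. In this section all integrals, over domains and over hypersurfaces, are taken with the weight $e^{-w}$, and $H_w$ and $\cL$ are defined by \eqref{eq:weighted}.

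\begin{defn}\label{def:energy}
Let $\Sigma$ be a closed, embedded, two-sided hypersurface in the interior of $N$ and let $f\in C^\infty(\Sigma)$. The \emph{extension energy} of $f$ is
\[E=\min\left\{\int_N|Du|^2\ :\ u\in H^1(N),\ u=f\text{ on }\Sigma\right\}\ .\]
We call the minimiser $u$ the \emph{extension} of $f$.
\end{defn}

The extension solves $\Delta_Nu-\ip{Dw}{Du}=0$ away from $\Sigma$, with the Neumann condition on $\partial N$. It is smooth up to $\Sigma$ from either side, and hence Lipschitz on $N$.

\begin{proposition}\label{prop:monotone}
Let $\Sigma_\tau$ be a smooth family of hypersurfaces as in Definition \ref{def:energy} with normal velocity $-H_w\nu$, and let $f$ solve \eqref{eq:drift} on $\Sigma_\tau$. Then the extension energy of $f(\cdot,\tau)$ satisfies
\begin{equation}\label{eq:monotone}
\frac{dE}{d\tau}=-\int_{N\setminus\Sigma_\tau}\left(|D^2u|^2+\Ric_w(Du,Du)\right)-\int_{\partial N}A^{\partial N}(Du,Du)\ .
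\end{equation}
In particular, if $\Ric_w\geq kg$ then $e^{k\tau}E(\tau)$ is nonincreasing.
\end{proposition}

\begin{proof}
Cut $N$ open along $\Sigma_\tau$. This gives a compact manifold $U_\tau$ whose boundary consists of $\partial N$ together with a hypersurface $S_\tau$ made of two copies of $\Sigma_\tau$. The manifolds $U_\tau$ vary smoothly, so $u$ is smooth in space and time on them. On $S_\tau$ let $\eta$ be the outward normal of $U_\tau$, let $A$ and $H_w$ be computed with respect to $\eta$, and put $q=D_\eta u$. The outward speed of $S_\tau$ is $-H_w$.

Let $\dot u$ be the time derivative of $u$ at a fixed point of $N$. Differentiating the boundary condition $u=f$ gives
\[\dot u=\cL f+H_wq\qquad\text{on }S_\tau\ .\]
Since $|Du|^2=|\n f|^2+q^2$ on $S_\tau$, an integration by parts yields
\begin{align}
\frac{dE}{d\tau}&=2\int_{U_\tau}\ip{Du}{D\dot u}-\int_{S_\tau}H_w|Du|^2\nonumber\\
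&=\int_{S_\tau}\left(2q\cL f+H_wq^2-H_w|\n f|^2\right)\ .\label{eq:hadamard}
\end{align}
On the other hand, the weighted Reilly formula \cite{Reilly,MaDu}, applied to our weighted harmonic function $u$, reads
\begin{align}
-\int_{U_\tau}\left(|D^2u|^2+\Ric_w(Du,Du)\right)&=\int_{S_\tau}\left(2q\cL f+H_wq^2+A(\n f,\n f)\right)\nonumber\\
&\qquad+\int_{\partial N}A^{\partial N}(Du,Du)\ .\label{eq:reilly}
\end{align}
The two copies of $\Sigma_\tau$ carry the same function $f$ and opposite normals. Therefore
\[\int_{S_\tau}A(\n f,\n f)=\int_{S_\tau}H_w|\n f|^2=0\ ,\]
and comparing \eqref{eq:hadamard} with \eqref{eq:reilly} gives \eqref{eq:monotone}. The last claim follows from $A^{\partial N}\geq0$.
\end{proof}

We will apply this in a Euclidean ball with $w=\frac14|z|^2$, for which $\Ric_w=\frac12g$.

\begin{cor}\label{cor:decay}
Let $f$ be caloric, and let $\Sigma_\tau$, $\tau_0\leq\tau\leq\tau_1$, be the rescaled flow about any point. If the open ball $B_R$ contains all of these hypersurfaces, then the extension energy in $\overline{B}_R$ satisfies
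\[E(\tau_1)\leq e^{-(\tau_1-\tau_0)/2}E(\tau_0)\ .\]
\end{cor}

\section{The H\"older estimate}

Throughout this section $C$ denotes a constant depending only on $n$.

\begin{theorem}\label{thm:holder}
Let $M_t$, $t\in[0,T)$, be a compact embedded MCF in $\bb{R}^{n+1}$, and let $f$ be a caloric function whose initial value has Lipschitz constant $L$. For $0\leq s\leq t<T$, $x\in M_t$ and $y\in M_s$, put $d=\max\{|x-y|,\sqrt{t-s}\}$. Then
\[|f(x,t)-f(y,s)|\leq CL\left(d+t^{1/4}d^{1/2}\right)\ .\]
\end{theorem}

Corollary \ref{cor:decay} controls an integral over the ambient space, while we need values at points of the flow. We pass from one to the other using the heat kernel of the flow, which we estimate first.

\subsection{Pointwise values from the energy}

Let $t_1<s$ and $y\in M_s$. By the maximum principle there is a probability measure $\pi$ on $M_{t_1}$ such that
\[f(y,s)=\int f(\cdot,t_1)\,d\pi\]
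for every caloric $f$. For supersolutions the same holds with $\geq$ in place of equality.

\begin{lemma}\label{lem:kernel}
Suppose that $|y|\leq\frac12$ and $\frac14\leq s-t_1\leq\frac12$. Then for all $p\in\bb{R}^{n+1}$ and $0<r\leq\frac12$,
\[\pi(B_r(p))\leq Cr^ne^{-|p|^2/4}\ .\]
\end{lemma}

\begin{proof}
Put $\theta(t)=r^2+t-t_1$ and $\Phi(z,t)=\theta^{-n/2}e^{-|z-p|^2/4\theta}$. By \eqref{eq:ambient},
\[\ho\Phi=\frac{\ip{z-p}{\nu}^2}{4\theta^2}\,\Phi\geq0\ .\]
As $\frac14\leq\theta(s)\leq\frac34$, we obtain
\[e^{-1/4}r^{-n}\pi(B_r(p))\leq\int\Phi(\cdot,t_1)\,d\pi\leq\Phi(y,s)\leq2^ne^{-|y-p|^2/3}\leq Ce^{-|p|^2/4}\ .\qedhere\]
\end{proof}

We recall the trace inequality of Meyers and Ziemer \cite{MeyersZiemer}. If a Radon measure $\widetilde\pi$ on $\bb{R}^{n+1}$ satisfies $\widetilde\pi(B_r(p))\leq Kr^n$ for all balls, then
\begin{equation}\label{eq:MZ}
\int|v|\,d\widetilde\pi\leq CK\int_{\bb{R}^{n+1}}|Dv|\,dz
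\end{equation}
for all compactly supported Lipschitz functions $v$.

\begin{lemma}\label{lem:pointwise}
In the situation of Lemma \ref{lem:kernel}, suppose that $M_{t_1}\subset B_{R-2}$. Let $u$ be a Lipschitz function on $B_R$, and let $c$ be its mean value over $B_R$ with respect to $e^{-|z|^2/4}dz$. Then
\[\int|u-c|\,d\pi\leq C\left(\int_{B_R}|Du|^2e^{-|z|^2/4}\,dz\right)^{1/2}\ .\]
\end{lemma}

\begin{proof}
Let $\widetilde\pi=e^{|z|^2/6}\pi$. For $r\leq\frac12$, Lemma \ref{lem:kernel} gives $\widetilde\pi(B_r(p))\leq Cr^ne^{-|p|^2/20}$. Summing over a lattice, the total mass of $\widetilde\pi$ is at most $C$. Hence $\widetilde\pi(B_r(p))\leq Cr^n$ for all $r>0$.

Choose a cutoff $0\leq\chi\leq1$ supported in $B_R$, with $\chi=1$ on $B_{R-2}$ and $|D\chi|\leq1$. We apply \eqref{eq:MZ} to $v=\chi(u-c)e^{-|z|^2/6}$, and then the Cauchy--Schwarz inequality:
\begin{align*}
\int|u-c|\,d\pi&\leq C\int_{B_R}\left(|Du|+(1+|z|)|u-c|\right)e^{-|z|^2/6}\,dz\\
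&\leq C\left(\int_{B_R}\left(|Du|^2+(u-c)^2\right)e^{-|z|^2/4}\,dz\right)^{1/2}\ .
\end{align*}
Since $B_R$ is convex, the Gaussian Poincar\'e inequality holds on it with constant $2$, see \cite{BrascampLieb}. This bounds the last term.
\end{proof}

\subsection{Proof of Theorem \ref{thm:holder}}

We may assume that $d>0$. Extend $f(\cdot,0)$ to an $L$-Lipschitz function $F$ on $\bb{R}^{n+1}$.

Suppose first that $t\leq2d^2$. For any $p\in\bb{R}^{n+1}$, the function $|z-p|^2+2nt+\e$ is caloric by \eqref{eq:ambient}, so its square root is a supersolution. Comparing $\pm(f-F(p))$ with $L$ times this square root and letting $\e\ra0$, we find
\[|f(z,t)-F(p)|\leq L\sqrt{|z-p|^2+2nt}\qquad\text{for }z\in M_t\ .\]
Taking $z=p=x$, and then doing the same at $(y,s)$, gives
\[|f(x,t)-f(y,s)|\leq L|x-y|+2L\sqrt{2nt}\leq CLd\ .\]

Now suppose that $t>2d^2$. The claim is invariant under translations and parabolic dilations, so we may assume that $x=0$ and $d=\frac12$. Put $t_1=t-\frac12>0$ and $t_0=t+\frac12\leq2t$. Consider the rescaled flow about $(0,t_0)$ for $-\log t_0\leq\tau\leq0$. It starts at $t_0^{-1/2}M_0$ and ends at $\Sigma_0=M_{t_1}$. Choose $R$ so that it stays inside $B_{R-2}$.

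At the initial time, $z\mapsto F(\sqrt{t_0}\,z)$ is a competitor in Definition \ref{def:energy}. Hence $E(-\log t_0)\leq CL^2t_0$, and Corollary \ref{cor:decay} gives
\[E(0)\leq CL^2t_0^{1/2}\ .\]
Let $u$ be the extension of $f(\cdot,t_1)$ and let $c$ be its Gaussian mean over $B_R$. Both $(x,t)$ and $(y,s)$ satisfy the hypotheses of Lemma \ref{lem:kernel}. By Lemma \ref{lem:pointwise},
\[|f(x,t)-c|+|f(y,s)-c|\leq CE(0)^{1/2}\leq CLt^{1/4}\ ,\]
which is the claim for $d=\frac12$.\qed

\begin{remark}
By Kantorovich duality, Theorem \ref{thm:holder} may be read as a statement about the flow alone. The heat kernel measures of $(x,t)$ and $(y,s)$ at time zero are at Wasserstein distance at most $C(d+t^{1/4}d^{1/2})$ in $\bb{R}^{n+1}$. This is false for immersed flows, as one sees at a point of self-intersection.
\end{remark}

\begin{remark}
Let $\Sigma$ be a closed embedded self-shrinker and suppose that $\cL\phi=-\lambda\phi$ with $\lambda>0$. Then $(1-t)^\lambda\phi$ is caloric on $\sqrt{1-t}\,\Sigma$, and Theorem \ref{thm:holder} gives $\lambda\geq\frac14$. This is the bound of Ding--Xin \cite{DingXin} and Cheng--Mejia--Zhou \cite{ChengMejiaZhou}. Any H\"older exponent larger than $\frac12$ would improve their bound. A Lipschitz estimate would give $\lambda\geq\frac12$, which is the analogue for self-shrinkers of Yau's first eigenvalue conjecture.
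\end{remark}

\section{Applications}

From now on $n\geq2$, the point $x_0$ is reached by the flow at time $T$, and $\Sigma_\tau$ is the rescaled flow about $(x_0,T)$. Constants may now depend on $M_0$. Let $\mu_\tau$ be the measure $e^{-|z|^2/4}\cH^n$ on $\Sigma_\tau$.

We use the following standard consequences of Huisken's monotonicity formula, see \cite{HuiskenMonotonicity,Ilmanen,Ecker}. The total mass of $\mu_\tau$ is at least $(4\pi)^{n/2}$, the integral $\iint H_w^2\,d\mu_\tau\,d\tau$ is finite, and
\begin{equation}\label{eq:area}
\cH^n(\Sigma_\tau\cap B_r(p))\leq Cr^n\qquad\text{for all }\tau,\ p,\ r\ .
\end{equation}
Every sequence $\tau_i\ra\infty$ has a subsequence along which $\Sigma_{\tau_i+s}$ converges as a measure, for every $s\in\bb{R}$, to a time independent integral varifold $V\neq0$ which is stationary for the Gaussian area. These limits describe the tangent flows at $(x_0,T)$.

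\begin{defn}\label{def:tame}
We call such a convergent sequence \emph{tame} if the following hold.
\begin{enumerate}
\item There is a closed set $S\subset\spt V$, which is a countable union of compact sets of finite $\cH^{n-2}$ measure, such that $\Gamma=\spt V\setminus S$ is a smooth embedded hypersurface.
\item There is a relatively closed null set $Z\subset\Gamma\times\bb{R}$ with the following property. Near each point of $(\Gamma\times\bb{R})\setminus Z$, and for large $i$, the flow $\Sigma_{\tau_i+s}$ is a finite union of normal graphs over $\Gamma$ which converge smoothly to zero.
\item The set $Z$ is \emph{removable}: for every open $O\subset\Gamma\times\bb{R}$, every bounded solution of $\partial_su=\cL u$ on $O\setminus Z$ extends to a solution on $O$.
\end{enumerate}
\end{defn}

The set $Z$ may move in time, and nothing is assumed about the flow near $S$ or $Z$. Examples of removable sets are the closed polar sets of heat potential theory (compare \cite{Watson}), such as closed sets of vanishing $n$-dimensional parabolic Hausdorff measure.

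\begin{theorem}[Multiplicity one]\label{thm:multone}
Suppose that every sequence $\tau_i\ra\infty$ has a tame subsequence. Then every tangent flow at $(x_0,T)$ has multiplicity one.
\end{theorem}

For a solution $f$ of \eqref{eq:drift} we write
\[\Var f(\tau)=\min_{c\in\bb{R}}\int(f-c)^2\,d\mu_\tau\ .\]
Theorem \ref{thm:holder} makes this decay at a definite rate. We will show that several sheets would support a solution which decays more slowly. We begin with the upper bound.

\begin{lemma}\label{lem:variance}
If $f(\cdot,\tau_0)$ has Lipschitz constant $L$, then $\Var f(\tau_0+s)\leq CL^2e^{-s/2}$ for all $s\geq0$.
\end{lemma}

\begin{proof}
We apply Theorem \ref{thm:holder} to the MCF $\sqrt{1-t}\,\Sigma_{\tau_0-\log(1-t)}$, $t\in[0,1)$. For $z,z'\in\Sigma_{\tau_0+s}$ it gives
\[|f(z)-f(z')|\leq CL\left(e^{-s/2}|z-z'|+e^{-s/4}|z-z'|^{1/2}\right)\ .\]
Square this and integrate in both variables, using \eqref{eq:area} and the lower bound on the mass.
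\end{proof}

\subsection{Limits of caloric functions}

Fix a tame sequence. By Fubini's theorem, after adding a constant to all the $\tau_i$ we may arrange that $Z_0=\{z:(z,0)\in Z\}$ is a null set.

We first describe the sheets. As $\cH^{n-1}(S)=0$, every closed curve in $\bb{R}^{n+1}\setminus S$ bounds a disc which misses $S$. Such a curve, if transverse to $\Gamma$, therefore meets $\Gamma$ an even number of times, and so $\Gamma$ is two-sided. By the constancy theorem, $V$ has a constant multiplicity on each component of $\Gamma$, and this is the number of graphs in Definition \ref{def:tame}(2). Since the flow is embedded, the graphs are disjoint, and we may order them by height.

Let $\widehat\Gamma$ be the disjoint union of the components of $\Gamma$, each repeated according to its multiplicity. We give $\widehat\Gamma$ the finite measure $\mu=e^{-|z|^2/4}\cH^n$, and we continue to write $Z$ for the lift of $Z$. The ordered graphs identify any compact subset of $(\widehat\Gamma\times\bb{R})\setminus Z$ with a part of the flow $\Sigma_{\tau_i+s}$, once $i$ is large.

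By \eqref{eq:area} and the usual covering argument \cite[Section 4.7.2]{EvansGariepy}, compact sets of finite $\cH^{n-2}$ measure have zero $2$-capacity with respect to $V$. By countable subadditivity, so does $S$. Thus there are Lipschitz cutoffs with compact support in $\bb{R}^{n+1}\setminus S$ which converge to $1$ in $H^1(\widehat\Gamma)$. By truncation it follows that $C_c^\infty(\widehat\Gamma)$ is dense in $H^1(\widehat\Gamma)$. Let $P_s=e^{s\cL}$ be the corresponding self-adjoint semigroup on $L^2(\widehat\Gamma)$. It fixes every locally constant function in $L^2$. We use the notation $\Var$ on $\widehat\Gamma$ as well.

\begin{lemma}\label{lem:limits}
Let $f_i$ solve \eqref{eq:drift} on $\Sigma_{\tau_i+s}$ for $s\geq0$, and suppose that $\int f_i^2\,d\mu_{\tau_i}$ is bounded. After passing to a subsequence, there is a function $u\in C((0,\infty);L^2(\widehat\Gamma))$ such that, for all $0<s<s'$,
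\[u(s')=P_{s'-s}u(s)\ ,\qquad \lim_{i\ra\infty}\Var f_i(\tau_i+s)=\Var u(s)\ .\]
If the initial values of the $f_i$ are uniformly bounded and converge smoothly to $\phi$ on compact subsets of $\widehat\Gamma\setminus Z_0$, then $u(s)=P_s\phi$.
\end{lemma}

\begin{proof}
Every solution of \eqref{eq:drift} satisfies
\begin{equation}\label{eq:L2}
\frac{d}{d\tau}\int f^2\,d\mu_\tau=-\int\left(2|\n f|^2+H_w^2f^2\right)d\mu_\tau\ .
\end{equation}
Applying this to $f-c$ shows that $\Var f$ is nonincreasing.

We need two further bounds. First, $f_i^2$ is a subsolution of the heat equation on the unrescaled flow. By the weighted form of Huisken's monotonicity formula \cite[Chapter 4]{Ecker}, its value at a point with $s>0$ is at most its integral at $s=0$ against the backward heat kernel centred at that point. For centres in a fixed compact subset of $\bb{R}^{n+1}\times(0,\infty)$, these kernels are bounded by a fixed multiple of $e^{-|z|^2/4}$. So the $f_i$ are uniformly bounded on such compact sets.

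Second, we have $\cL|z|^2=2n-2H_w\ip{z}{\nu}-|z|^2$. Multiplying by $f^2$, integrating by parts and using Young's inequality gives
\[\int|z|^2f^2\,d\mu_\tau\leq C\int\left(f^2+|\n f|^2+H_w^2f^2\right)d\mu_\tau\ .\]
By \eqref{eq:L2}, the integrals $\iint|z|^2f_i^2$ are therefore bounded on bounded time intervals.

By interior estimates, a subsequence of the $f_i$ converges smoothly on compact subsets of $(\widehat\Gamma\times(0,\infty))\setminus Z$ to a solution $u$ of $\partial_su=\cL u$. This solution is locally bounded near $Z$, so it extends across $Z$. By \eqref{eq:L2} and Fatou's lemma, $u\in L^2_{\mathrm{loc}}((0,\infty);H^1(\widehat\Gamma))$. As $C_c^\infty(\widehat\Gamma)$ is dense in $H^1(\widehat\Gamma)$, the usual energy argument shows that $u$ is continuous in $L^2$ and that $u(s')=P_{s'-s}u(s)$.

The area measures converge, and $S$ and $Z$ are null. So within any bounded region of space-time, the part of the flow which is not covered by graphs over a large compact set has arbitrarily small measure when $i$ is large. Together with the two bounds above, this shows that $\int f_i\,d\mu_{\tau_i+s}$ and $\int f_i^2\,d\mu_{\tau_i+s}$ converge in $L^1_{\mathrm{loc}}(ds)$ to $\int u\,d\mu$ and $\int u^2\,d\mu$. The total masses converge by \eqref{eq:area}. Hence the variances converge in $L^1_{\mathrm{loc}}(ds)$. They are monotone in $s$ and the limit is continuous, so they converge for every $s>0$.

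In the last case $u$ is bounded, by the maximum principle. Local estimates up to the initial time show that $u(s)\ra\phi$ pointwise on $\widehat\Gamma\setminus Z_0$ as $s\ra0$. As $Z_0$ is null, the convergence also holds in $L^2$, and so $u(s)=P_s\phi$.
\end{proof}

\begin{lemma}\label{lem:gap}
For a tame sequence, $\Gamma$ is connected, and the spectrum of $-\cL$ on $L^2(\widehat\Gamma)$ is contained in $\{0\}\cup[\frac14,\infty)$.
\end{lemma}

\begin{proof}
Take $\phi\in C_c^\infty(\bb{R}^{n+1}\setminus S)$, and let $f_i$ have initial value $\phi|_{\Sigma_{\tau_i}}$. These initial values are uniformly Lipschitz. Writing $\widehat\phi$ for the lift of $\phi$ to $\widehat\Gamma$, Lemmas \ref{lem:variance} and \ref{lem:limits} give
\[\Var(P_s\widehat\phi)\leq C_\phi e^{-s/2}\qquad\text{for all }s>0\ .\]
Therefore the spectral projection of $\widehat\phi$ to $[0,\frac14)$ is a constant. By density, the same is true for the lift of any function in $L^2(\Gamma,\|V\|)$, with the Gaussian weight. Applied to the indicator function of a component, this shows that $\Gamma$ is connected. It then shows that $-\cL$ has no spectrum in $(0,\frac14)$ on $\Gamma$. Since $\widehat\Gamma$ is a finite union of copies of $\Gamma$, the claim follows.
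\end{proof}

\subsection{Persistence of slow decay}

The next lemma is a three-interval argument of the kind used by Simon \cite{Simon}. It is the only place where we need tameness for all sequences.

\begin{lemma}\label{lem:three}
Under the hypothesis of Theorem \ref{thm:multone}, there is a $\tau_*$ with the following property. If $\tau\geq\tau_*$ and $f$ solves \eqref{eq:drift} from time $\tau$ onwards, then
\[\Var f(\tau+1)\geq e^{-1/4}\Var f(\tau)\quad\Longrightarrow\quad\Var f(\tau+2)\geq e^{-1/4}\Var f(\tau+1)\ .\]
\end{lemma}

\begin{proof}
Suppose that this fails for $f_i$ at times $\tau_i\ra\infty$, which we may take to be tame. Then $\Var f_i(\tau_i+1)>0$. After adding constants and scaling, we may assume that
\[\int f_i^2\,d\mu_{\tau_i}\leq e^{1/4}\ ,\qquad\Var f_i(\tau_i+1)=1\ ,\qquad\Var f_i(\tau_i+2)\leq e^{-1/4}\ .\]
The first part of Lemma \ref{lem:limits} does not use the set $Z_0$, so we may apply it without shifting the $\tau_i$. Let $u$ be the limit and put $v(s)=\Var u(s)$. By the spectral theorem and Lemma \ref{lem:gap},
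\[v(s)=\int e^{-2\lambda(s-1)}\,dm(\lambda)\qquad\text{for }s>0\ ,\]
where $m$ is a probability measure on $\{0\}\cup[\frac14,\infty)$. We have $v(s)\leq e^{1/4}$ for all $s>0$, and $v(2)\leq e^{-1/4}$. Hence
\[2\geq e^{-1/4}\lim_{s\ra0}v(s)+e^{1/4}v(2)=\int2\cosh\left(2\lambda-\tfrac14\right)dm(\lambda)\geq2\cosh\tfrac14\ ,\]
which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multone}]
Any tangent flow is the limit of a tame sequence, and we arrange as above that $Z_0$ is null. By Lemma \ref{lem:gap}, $\widehat\Gamma$ consists of $\theta$ copies of the connected hypersurface $\Gamma$. Suppose that $\theta\geq2$.

The indicator function of the lowest copy has positive variance and is fixed by $P_1$. We approximate it in $L^2$ by a smooth function $\phi$ with compact support in the lowest copy, away from $Z_0$, so closely that
\[\Var(P_1\phi)>e^{-1/4}\Var\phi>0\ .\]
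Let $f_i$ be the solution of \eqref{eq:drift} whose value at time $\tau_i$ is $\phi$ on the lowest graph and zero on the rest of $\Sigma_{\tau_i}$. Then $\Var f_i(\tau_i)\ra\Var\phi$. By Lemma \ref{lem:limits} we may fix one $i$ such that $\tau_i\geq\tau_*$ and
\[\Var f_i(\tau_i+1)\geq e^{-1/4}\Var f_i(\tau_i)>0\ .\]
Lemma \ref{lem:three} and induction now give
\[\Var f_i(\tau_i+j)\geq e^{-j/4}\Var f_i(\tau_i)\qquad\text{for all }j\in\bb{N}\ .\]
However, $f_i(\cdot,\tau_i)$ is a smooth function on a compact embedded hypersurface, so it has a finite Lipschitz constant $L_i$. Lemma \ref{lem:variance} gives $\Var f_i(\tau_i+j)\leq CL_i^2e^{-j/2}$, a contradiction for large $j$. Hence $\theta=1$.
\end{proof}

We finish with a criterion on the original flow. It allows the curvature to blow up at an arbitrary rate along a submanifold of dimension $n-2$.

\begin{cor}\label{cor:submanifold}
Let $K\subset\bb{R}^{n+1}$ be an $(n-2)$-dimensional $C^1$ submanifold through $x_0$. Suppose that for every $\e>0$ there is a $C_\e$ such that, for $t$ close to $T$, we have $(T-t)|A|^2\leq C_\e$ at all points $x\in M_t$ with
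\[\dist(x,K)\geq\e\sqrt{T-t}\ ,\qquad|x-x_0|\leq\e^{-1}\sqrt{T-t}\ .\]
Then every tangent flow at $(x_0,T)$ has multiplicity one.
\end{cor}

\begin{proof}
Let $\Pi$ be the tangent space of $K$ at $x_0$, and consider a convergent sequence with limit $V$. On compact subsets of $(\bb{R}^{n+1}\setminus\Pi)\times\bb{R}$, the flows $\Sigma_{\tau_i+s}$ have uniformly bounded curvature for large $i$. By interior estimates \cite[Chapter 3]{Ecker} and \eqref{eq:area}, they are locally unions of a bounded number of graphs, and a subsequence of these converges smoothly. The limiting sheets satisfy $H_w=0$, because $\iint H_w^2\,d\mu_\tau\,d\tau$ is finite. They do not cross, because the flow is embedded. By the strong maximum principle, any two of them are locally either disjoint or equal. So the subsequence is tame, with $S=\spt V\cap\Pi$ and $Z=\emptyset$, and Theorem \ref{thm:multone} applies.
\end{proof}

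\begin{remark}
The hypothesis holds, for example, if $|A|\leq C(T-t)^{-1/2}+C\dist(x,K)^{-1}$ near $x_0$. In general, Theorem \ref{thm:multone} shows what a counterexample to Ilmanen's conjecture would have to look like. Along some sequence of rescalings, either the limit has a large singular set, or smooth convergence fails on a set which is not removable for the heat equation.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Andrews} B. Andrews, \emph{Noncollapsing in mean-convex mean curvature flow}, Geom. Topol. \textbf{16} (2012), 1413--1418.

\bibitem{BamlerKleiner} R. Bamler and B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BrascampLieb} H. J. Brascamp and E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

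\bibitem{ChengMejiaZhou} X. Cheng, T. Mejia and D. Zhou, \emph{Eigenvalue estimate and compactness for closed $f$-minimal surfaces}, Pacific J. Math. \textbf{271} (2014), 347--367.

\bibitem{ChoiSchoen} H. I. Choi and R. Schoen, \emph{The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. \textbf{81} (1985), 387--394.

\bibitem{ChoiWang} H. I. Choi and A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. \textbf{18} (1983), 559--562.

\bibitem{ColdingMinicozzi} T. H. Colding and W. P. Minicozzi II, \emph{Distance between minimal surfaces and flows}, arXiv:2605.10589.

\bibitem{DingXin} Q. Ding and Y. L. Xin, \emph{Volume growth, eigenvalue and compactness for self-shrinkers}, Asian J. Math. \textbf{17} (2013), 443--456.

\bibitem{Ecker} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

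\bibitem{EvansGariepy} L. C. Evans and R. F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{Hamilton} R. Hamilton, \emph{Isoperimetric estimates for the curve shrinking flow in the plane}, Modern methods in complex analysis, Ann. of Math. Stud. \textbf{137} (1995), 201--222.

\bibitem{HuiskenMonotonicity} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. \textbf{31} (1990), 285--299.

\bibitem{HuiskenDistance} G. Huisken, \emph{A distance comparison principle for evolving curves}, Asian J. Math. \textbf{2} (1998), 127--133.

\bibitem{Ilmanen} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.

\bibitem{LiWang} H. Li and B. Wang, \emph{On Ilmanen's multiplicity-one conjecture for mean curvature flow with type-I mean curvature}, J. Eur. Math. Soc. \textbf{24} (2022), 37--135.

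\bibitem{MaDu} L. Ma and S.-H. Du, \emph{Extension of Reilly formula with applications to eigenvalue estimates for drifting Laplacians}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010), 1203--1206.

\bibitem{MeyersZiemer} N. G. Meyers and W. P. Ziemer, \emph{Integral inequalities of Poincar\'e and Wirtinger type for BV functions}, Amer. J. Math. \textbf{99} (1977), 1345--1360.

\bibitem{Reilly} R. C. Reilly, \emph{Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459--472.

\bibitem{ShengWang} W. Sheng and X.-J. Wang, \emph{Singularity profile in the mean curvature flow}, Methods Appl. Anal. \textbf{16} (2009), 139--155.

\bibitem{Simon} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, Harmonic mappings and minimal immersions, Lecture Notes in Math. \textbf{1161}, Springer, 1985, 206--277.

\bibitem{Watson} N. A. Watson, \emph{Introduction to heat potential theory}, Math. Surveys Monogr. \textbf{182}, Amer. Math. Soc., 2012.

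\bibitem{White} B. White, \emph{The size of the singular set in mean curvature flow of mean-convex sets}, J. Amer. Math. Soc. \textbf{13} (2000), 665--695.

\end{thebibliography}

\end{document}
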